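# Frustrated ferromagnetic spin-1/2 chains: a variational proof of the 5/3 law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the spin-1/2 Heisenberg chain with ferromagnetic nearest and antiferromagnetic next-to-nearest neighbor interactions, at distance $\delta$ from the helimagnet/ferromagnet transition point. By rewriting its energy in terms of a vector-valued chirality, we prove that the ground state energy per site is asymptotic to $-\frac3{10}(3\pi)^{2/3}\delta^{5/3}$. This establishes the exponent conjectured by Dmitriev and Krivnov and identifies the constant. We also show that the spin correlations are locally those of a helix with pitch angle $(3\pi\delta)^{1/3}$, and that the rescaled magnetization curve converges to a step.

## 1 Introduction

In several copper oxides the magnetic ions form chains along which a ferromagnetic (F) exchange between nearest neighbors competes with an antiferromagnetic (AF) one between next-to-nearest neighbors. The spins have length $1/2$. In some compounds the ratio of the two couplings is close to the value at which ferromagnetism is lost (see [8, 13] and the references therein). In this paper we determine the leading behavior of the quantum ground state in this regime.

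The model is the F-AF chain

$$
H=-J_1\sum_i\Big(S_i\cdot S_{i+1}-\tfrac14\Big)+\sum_i\Big(S_i\cdot S_{i+2}-\tfrac14\Big),\qquad J_1=4(1-\delta),\tag{1.1}
$$

where the $S_i$ are spin-1/2 operators. Fully polarized states have zero energy, and they are ground states exactly when $\delta\le0$ [2]. At $\delta=0$ they are degenerate with an explicit singlet [9]. We are interested in small $\delta>0$.

For classical planar spins this regime was analyzed by Cicalese and Solombrino [6] (see [4, 5] for extensions). Their idea is to write the energy as a sum of squares and to take as unknown the chirality $w_i$, the sine of half the oriented angle between neighboring spins. The energy then becomes, to leading order, a gradient term $\sum|w_{i+1}-w_i|^2$ plus a quartic double-well potential. Its minimizers are helices with pitch angle of order $\delta^{1/2}$, and their energy per site is of order $-\delta^2$.

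For spin 1/2 even the exponents have been disputed. Spin-wave and bosonic approximations retain the order $-\delta^2$ [10, 18], and the exponent has been studied numerically in [12]. Dmitriev and Krivnov [7] obtained from a mean-field trial state an upper bound of order $-\delta^{12/7}$. They conjectured that the true exponent is $5/3$, and with Richter they supported this by a scaling analysis of an infrared divergent perturbation series [8]. That analysis shows that the quartic term cancels for spin 1/2, and predicts that a fifth power with an undetermined coefficient replaces it. To our knowledge neither a lower nor an upper bound of order $-\delta^{5/3}$ has been proved. We are thus led to the following problem:

- (i) find the asymptotics of the ground state energy per site as $\delta\to0$;
- (ii) decide whether the ground states are helical, and find their pitch;
- (iii) find the magnetic field needed to polarize them.

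Theorem 4.1, our main result, answers the three questions. The energy per site is

$$
-\tfrac3{10}(3\pi)^{2/3}\,\delta^{5/3}\,(1+o(1)).
$$

At distances of order $\delta^{-1/3}$ the spin correlations are those of a planar helix with pitch angle $(3\pi\delta)^{1/3}$. For fields of order $\delta^{5/3}$ the magnetization tends to zero below the threshold $\frac35(3\pi)^{2/3}\delta^{5/3}$, and to its saturation value above it. A magnetization jump near the transition point was found numerically and by approximate methods in [1, 3, 10, 14]. The field theory of [3] places it at a field of order $\delta^2$.

The proof carries the change of variables of [6] over to the quantum chain. The chirality $w_i$ is now the vector obtained by contracting the wave function with a singlet on the bond $(i,i+1)$ and deleting these two sites. The energy becomes

$$
\sum_i\|w_{i+1}-w_i\|^2-4\delta\sum_i\|w_i\|^2,
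$$

with no quartic term. What stabilizes it is an uncertainty principle between removing and inserting singlets. We show that it yields the effective potential $\frac{|\varphi|^5}{15\pi}-\frac{\delta\varphi^2}2$ for the pitch angle $\varphi$.

Some of our tools come from elsewhere. The relations between removal and insertion are those of the Temperley–Lieb calculus [15], and operators changing the length of a chain appear, for a different purpose, in [16]. The trial state is a Bogoliubov state, localized in Fock space as in [11]. It needs a cubic correction, an idea used by Yau and Yin [17] for the dilute Bose gas.

All our statements concern the limit $\delta\to0$. We make no claim about long-range order or about a discontinuity of the magnetization at fixed $\delta$. Nor do we treat higher spins, for which the classical exponents are expected [8].

## 2 Notation and Preliminaries

We write $\nabla f_i=f_{i+1}-f_i$ and $\Delta f_i=f_{i+1}-2f_i+f_{i-1}$. The integer part of $x$ is $[x]$. Constants $C$ may change from line to line and never depend on $\delta$.

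Let $\mathcal H_n=(\mathbb C^2)^{\otimes n}$. For $x,y\in\mathbb C^2$ set $x\wedge y=x_\uparrow y_\downarrow-x_\downarrow y_\uparrow$. The operator $Q_{i,j}=\frac14-S_i\cdot S_j$ projects onto the singlet of the sites $i,j$, and $1-2Q_{i,j}$ exchanges these sites. We abbreviate $Q_i=Q_{i,i+1}$. By $|x\rangle$ and $|x,y\rangle$ we denote the basis vectors with down spins exactly at the indicated sites.

A linear map between two of the spaces $\mathcal H_n$ is *invariant* if it intertwines the actions of $SU(2)$. A vector with $m$ down spins which is annihilated by the total raising operator is a highest weight vector of spin $n/2-m$. For $\sum_xa_x|x\rangle$ this condition means $\sum_x a_x=0$. We denote by $\mathcal F_n$ the symmetric subspace, which is the only multiplet of spin $n/2$. We denote by $\mathcal Z_n$ the multiplet of spin $n/2-1$ generated by

$$
\zeta_n=\sum_{x=1}^n\Big(x-\frac{n+1}2\Big)|x\rangle .
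$$

The projections onto $\mathcal F_n^\perp$ and $(\mathcal F_n\oplus\mathcal Z_n)^\perp$ are called $\Pi_n'$ and $\Pi_n$, respectively.

The restriction of a positive functional $\nu$ to $n$ consecutive sites can be written as $\nu(X)=\langle\psi,X\psi\rangle$ with $\psi\in\mathcal H_n\otimes\mathcal K$, for an auxiliary space $\mathcal K$. We say that $\psi$ *represents* $\nu$. We always take $n$ so large that all the indices which occur make sense.

We finally recall some standard bounds in a bosonic Fock space with vacuum $\Omega$. If $\Phi$ has at most $n$ particles, then

$$
\|a(f)\Phi\|,\ \|a^*(f)\Phi\|\le\sqrt{n+1}\,\|f\|\|\Phi\|,\qquad \sum_x\|a(f_x)\Phi\|^2\le n\|\mathsf G\|\|\Phi\|^2,\tag{2.1}
$$

where $\mathsf G$ is the Gram matrix of the $f_x$. If $X,Y$ are of the form $a(f)+a^*(g)$ and $\langle\cdot\rangle$ is the vacuum expectation, then

$$
\|XY\Omega\|\le|\langle XY\rangle|+\sqrt2\,\|X\Omega\|\|Y\Omega\|.\tag{2.2}
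$$

## 3 The energy model: the quantum chirality

In this section we introduce the order parameter and prove a lower bound of the correct order. From now on

$$
k=(3\pi\delta)^{1/3},
$$

and we include a magnetic field $\beta k^5$, with $\beta\in\mathbb R$ fixed. The energy per site of a translation invariant state $\omega$ of the infinite chain is

$$
E_{\delta,\beta}(\omega)=\omega\big(4(1-\delta)Q_{1,2}-Q_{1,3}-\beta k^5S^z_1\big).
$$

We denote its minimum by $e(\delta,\beta)$ and call the minimizers *ground states*.

**Remark 3.1.** The number $e(\delta,\beta)$ is the limit of the lowest eigenvalue per site of (1.1), with the field added, on a ring of $n$ sites. Indeed, a translation invariant state can be restricted to $n$ sites, and a state of $n$ sites can be repeated periodically and averaged over translations. Both operations change the energy per site by $O(1/n)$. In particular, every weak-$*$ limit point of translation averaged ground states of rings is a minimizer.

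Let $T_i:\mathcal H_n\to\mathcal H_{n-2}$ be the invariant map which replaces the factors $x\otimes y$ at the sites $i,i+1$ by the number $(x\wedge y)/\sqrt2$. The remaining sites are relabeled in order. We use the same symbol for every $n$, so that $T_i^*:\mathcal H_n\to\mathcal H_{n+2}$ inserts a singlet at the positions $i,i+1$. Directly from the definition,

$$
T_i^*T_i=Q_i,\qquad T_iT_i^*=1,\qquad T_iT_{i+1}^*=-\tfrac12,\qquad T_iT_{j+2}^*=T_j^*T_i\quad(j\ge i).\tag{3.1}
$$

The order parameter associated with a vector $\psi$ is

$$
w_i=T_i\psi .
$$

All the $w_i$ belong to the same space. Since $(x\wedge z)y=(x\wedge y)z+(y\wedge z)x$, the contraction of the sites $i,i+2$ equals $T_i+T_{i+1}$. Hence $\langle\psi,Q_{i,i+2}\psi\rangle=\|w_i+w_{i+1}\|^2$. Setting $h_i=2Q_i+2Q_{i+1}-Q_{i,i+2}$, the parallelogram law gives

$$
\langle\psi,h_i\psi\rangle=\|w_{i+1}-w_i\|^2,\qquad\langle\psi,Q_i\psi\rangle=\|w_i\|^2.\tag{3.2}
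$$

Moreover, as $4\delta=4k^3/(3\pi)$,

$$
\frac{E_{\delta,\beta}(\omega)}{k^5}=\frac{\omega(h_1)}{k^5}-\frac1{6\pi}\,\frac{8\,\omega(Q_1)}{k^2}-\beta\,\omega(S_1^z).\tag{3.3}
$$

### 3.1 Ground states at the transition point

We need two facts about the kernels of the operators $h_i$.

**Proposition 3.2.** *(a) On $\mathcal H_3$ the operator $P=1-h_1/3$ is an orthogonal projection, and*

$$
P(S_1-2S_2+S_3)P=-2S_2Q_{1,3}.
$$

*(b) On $\mathcal H_N$, with $N\ge4$,*

$$
\Pi_N'\le C_N\sum_{i=1}^{N-1}Q_i,\qquad \Pi_N\le C_N\Big(\sum_{i=1}^{N-2}h_i+\sum_{j=3}^{N-1}Q_1Q_j\Big).
$$

*Proof.* (a) We have $Q_{1,2}+Q_{2,3}+Q_{1,3}=\frac32\Pi_3'$. Thus $h_1=3(\Pi_3'-Q_{1,3})$, and $P$ projects onto $\mathcal F_3\oplus\operatorname{ran}Q_{1,3}$. The exchange of the sites $1$ and $3$ has opposite signs on the two summands and commutes with $S_1-2S_2+S_3$, so there are no mixed terms. The three spins have the same compression to $\mathcal F_3$, while $S_1+S_3$ vanishes on $\operatorname{ran}Q_{1,3}$. This gives the formula.

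(b) In finite dimension it suffices to compare kernels. A vector annihilated by all the $Q_i$ is symmetric, which proves the first inequality.

The kernel of the second sum is $SU(2)$-invariant, so it is enough to consider a highest weight vector $\psi$ in it. By (3.2) all the $w_i$ equal the same vector $w$. Since $\|T_jw\|^2=\langle\psi,Q_1Q_{j+2}\psi\rangle=0$ for $1\le j\le N-3$, we have $w\in\mathcal F_{N-2}$. If $w=0$, then $\psi\in\mathcal F_N$. Otherwise $\psi$ has the same spin $N/2-1$ as $w$, so $\psi=\sum a_x|x\rangle$ with $\sum a_x=0$. In this case $w_i=2^{-1/2}\nabla a_i\,|\uparrow\cdots\uparrow\rangle$. Hence $a$ is affine and $\psi\in\mathcal Z_N$. ∎

### 3.2 A priori estimates

Given a real $F\in C_c^\infty(0,M)$ and a large real number $m$, we set

$$
g_i=m\Big(F\big(\tfrac im\big)-F\big(\tfrac{i-1}m\big)\Big),\qquad T(g)=\sum_ig_iT_i,\qquad T^*(g)=\sum_ig_iT_i^*.\tag{3.4}
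$$

Note that $\sum g_i=0$, $|g_i|\le C$ and $|\nabla g_i|\le C/m$. The following formula is the uncertainty principle mentioned in the Introduction.

**Proposition 3.3.** *Let $\rho=\max_{1\le i\le Mm}\|w_i-w_1\|$. As $m\to\infty$, uniformly in $\psi$,*

$$
\begin{aligned}
\|T^*(g)\psi\|^2={}&\|T(g)\psi\|^2+\frac{\|\psi\|^2}{2m}\Big(\int F''^2+o(1)\Big)\\
&-3m\|w_1\|^2\Big(\int F'^2+o(1)\Big)+O\big(m\rho(\|w_1\|+\rho)\big).
\end{aligned}\tag{3.5}
$$

*Moreover, there is a universal constant $C$ such that, for all integers $m\ge1$ and $j$,*

$$
Q_j\le C\Big(m^{-2}+m^2\sum_{i=j}^{j+m-1}h_i\Big).\tag{3.6}
$$

*Proof.* By (3.1),

$$
\|T^*(g)\psi\|^2=\frac{\|\psi\|^2}2\sum_i(\nabla g_i)^2+2\sum_{i\le j}g_ig_{j+2}\operatorname{Re}\langle w_i,w_j\rangle .
$$

Expanding $\|T(g)\psi\|^2$ as well, we obtain

$$
\|T^*(g)\psi\|^2-\|T(g)\psi\|^2=\frac{\|\psi\|^2}2\sum_i(\nabla g_i)^2+\sum_ig_i^2\|w_i\|^2+2\sum_{i\le j}g_i(g_{j+2}-g_j)\operatorname{Re}\langle w_i,w_j\rangle .
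$$

The absolute values of the coefficients in the last two sums add up to $O(m)$. Replacing every $w_i$ by $w_1$ therefore produces the last error term in (3.5). Since $\sum_{j\ge i}(g_{j+2}-g_j)=-g_i-g_{i+1}$, these two sums then become $-\|w_1\|^2\sum_ig_i(g_i+2g_{i+1})$. Convergence of Riemann sums gives (3.5).

Now fix $M=1$ and $F\ne0$. As $\sum g_i=0$, we have $\|T(g)\psi\|\le Cm\rho$. The left side of (3.5) is nonnegative, so Young's inequality gives, for large $m$,

$$
\|w_1\|^2\le C\big(m^{-2}\|\psi\|^2+m\rho^2\big).
$$

Since $\rho^2\le m\sum_{i=1}^m\|\nabla w_i\|^2$, this is (3.6) up to a translation. The remaining values of $m$ are covered by enlarging $C$. ∎

Optimizing $m$ in (3.6), we find that every translation invariant state satisfies

$$
\omega(Q_1)\le C\,\omega(h_1)^{2/5}.\tag{3.7}
$$

By (3.3) this already implies $e(\delta,0)\ge-C\delta^{5/3}$. Since $e(\delta,\beta)\le0$, it also implies that ground states satisfy

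$$
\omega(h_1)\le Ck^5.\tag{3.8}
$$

Let $k\to0$ along a sequence. We call positive functionals $\nu=\nu_k$ on the sites $i\ge1$ *admissible* if $\nu_k\le\omega_k$ on these sites, for some translation invariant states $\omega_k$ satisfying (3.8).

**Proposition 3.4.** *Let $\nu$ be admissible and represented by $\psi$. The following estimates hold uniformly in the sites involved.*

*(a) We have $\|w_i\|\le Ck$ and $\|w_i-w_j\|\le C|i-j|k^{5/2}$. On any $N\ge4$ consecutive sites, $\nu(\Pi_N)\le C_Nk^{16/5}$.*

*(b) Let $X$ be a fixed invariant operator on $\mathcal H_N$, $N\ge4$, which vanishes on $\mathcal F_N$. If it is placed on the sites $i,\dots,i+N-1$, then*

$$
\nu(X)=2\langle\zeta_N,X\zeta_N\rangle\,\|w_i\|^2+O(k^{13/5}).
$$

*(c) Let $\omega$ be translation invariant and satisfy (3.8). Then $\mathcal C(r)=4\,\omega(S_0\cdot S_r)$ satisfies*

$$
\Delta\mathcal C(r+1)=-32\,\omega(S_0\cdot S_r\,Q_{r+1})+O(k^{5/2})\qquad(r\ge1).\tag{3.9}
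$$

*Proof.* (a) The first two bounds follow from (3.2), (3.7) and (3.8). For $j\ge i+2$ the projection $Q_i$ commutes with both sides of (3.6), and $Q_ih_l\le h_l$ for $l\ge j$. Hence, choosing $m=[k^{-3/5}]$,

$$
\nu(Q_iQ_j)\le C(m^{-2}k^2+m^3k^5)\le Ck^{16/5}.
$$

Now apply Proposition 3.2(b).

(b) Let $Y=X-2\langle\zeta_N,X\zeta_N\rangle Q_i$. It is invariant and vanishes on $\mathcal F_N$, so $Y=\Pi'_NY\Pi'_N$. Since $\langle\zeta_N,Q_i\zeta_N\rangle=\frac12$, Schur's lemma shows that the compression of $Y$ to $\mathcal Z_N$ vanishes. Therefore

$$
|\nu(Y)|\le2\|Y\|\,\nu(\Pi_N)^{1/2}\nu(\Pi_N')^{1/2}\le Ck^{8/5}\,k .
$$

(c) Apply Proposition 3.2(a) to the sites $r,r+1,r+2$. As $\omega(1-P)\le Ck^5$, the Cauchy–Schwarz inequality gives

$$
\Delta\mathcal C(r+1)=-8\,\omega(S_0\cdot S_{r+1}Q_{r,r+2})+O(k^{5/2}).
$$

After the sites $r,r+2$ are contracted, the middle spin has the label $r$. The expectation on the right is thus

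$$
\langle w_r+w_{r+1},S_0\cdot S_r(w_r+w_{r+1})\rangle=4\langle w_{r+1},S_0\cdot S_r\,w_{r+1}\rangle+O(k^{7/2}),
$$

which proves (3.9). ∎

## 4 Scaling of the energy close to the transition point and helical ground states

We can now state the main result.

**Theorem 4.1.** *Let $k=(3\pi\delta)^{1/3}$, and let $\omega_{\delta,\beta}$ be any minimizer of $E_{\delta,\beta}$. As $\delta\to0^+$ the following statements hold.*

*(i) The energy in zero field satisfies*

$$
e(\delta,0)=-\frac{k^5}{10\pi}(1+o(1))=-\frac3{10}(3\pi)^{2/3}\delta^{5/3}(1+o(1)).
$$

*(ii) We have $8k^{-2}\omega_{\delta,0}(Q_1)\to1$ and, for every $M>0$,*

$$
\max_{1\le r\le M/k}\big|4\,\omega_{\delta,0}(S_0\cdot S_r)-\cos(kr)\big|\to0 .
$$

*(iii) For every $\beta\in\mathbb R$,*

$$
\frac{e(\delta,\beta)}{k^5}\to-\max\Big\{\frac1{10\pi},\frac{|\beta|}2\Big\},\qquad
\omega_{\delta,\beta}(S_0^z)\to\begin{cases}0&\text{if }|\beta|<\frac1{5\pi},\\[2pt] \frac12\operatorname{sign}\beta&\text{if }|\beta|>\frac1{5\pi}.\end{cases}
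$$

The proof rests on two propositions. The first is a sharp lower bound. We state it without translation invariance, because it will also be applied to conditioned states.

**Proposition 4.2.** *Let $\nu$ be admissible, with $\nu(1)\to\mu$ and $8k^{-2}\nu(Q_1)\to p$. Then, for every $\lambda>0$,*

$$
\liminf_{M\to\infty}\ \liminf_{k\to0}\ \frac1{Mk^4}\sum_{1\le i\le M/k}\nu(h_i)\ \ge\ \frac{p\lambda^3}{6\pi}-\frac{\mu\lambda^5}{10\pi}.
$$

*Proof.* Let $\psi$ represent $\nu$. Fix a real $F\in C_c^\infty(0,M)$ and define $g$ by (3.4) with $m=1/k$. By Proposition 3.4(a),

$$
\|w_i-w_1\|\le Ck^{3/2}\qquad(1\le i\le M/k).\tag{4.1}
$$

Discarding the left side of (3.5) would lose a constant factor. We claim that in fact

$$
\|T^*(g)\psi\|^2\ge\|w_1\|^2\sum_ig_i^2-o(k).\tag{4.2}
$$

**Step 1: a test vector.** Fix an integer $R\ge2$ and put $D=2R+1$. In $\mathcal H_{R+1}\otimes\mathcal H_{R+1}=\mathcal H_{2R+2}$ consider

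$$
\eta=\Big(|R+1\rangle-\frac1R\sum_{x=1}^R|x\rangle\Big)\otimes\Big(|1\rangle-\frac1R\sum_{y=2}^{R+1}|y\rangle\Big)=\sum_{x<y}\eta(x,y)\,|x,y\rangle .
$$

The numbers $\alpha_r=\sum_x\eta(x,x+r)$ satisfy $\alpha_1=1$ and $|\alpha_r|\le3/R$ for $2\le r\le D$. They vanish for $r>D$. Hence

$$
\sum_r\alpha_r^2\le1+18/R.\tag{4.3}
$$

Both $\eta$ and $\zeta_{2R}$ are highest weight vectors of spin $R-1$. There is thus an invariant map $V:\mathcal H_{2R}\to\mathcal H_{2R+2}$ with $V\zeta_{2R}=\eta/\sqrt2$ which vanishes on $\mathcal Z_{2R}^\perp$. Let $V_i$ be this map acting on the sites $i,\dots,i+2R-1$, and let $V(g)=\sum g_iV_i$. The range of $V$ has spin $R-1$, so $V^*=V^*\Pi_{2R+2}$. By Proposition 3.4(a),

$$
\|V_i^*\psi\|\le Ck^{8/5}.\tag{4.4}
$$

We shall use the inequality

$$
\|T^*(g)\psi\|^2\ge-2\operatorname{Re}\langle T^*(g)\psi,V(g)\psi\rangle-\|V(g)\psi\|^2.\tag{4.5}
$$

Both terms on the right are double sums over $i,j$. In estimating them we let constants depend on $F$ and $R$.

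**Step 2: the terms with $|i-j|>D$.** Here the operators act on disjoint sets of sites, and only the labels change. For $j>i+D$ we have $T_jV_i=V_iT_{j-2}$ and $V_i^*V_j=V_{j-2}V_i^*$. For $j<i-D$ we have $T_jV_i=V_{i-2}T_j$.

By (4.4), the contribution of these terms to $\|V(g)\psi\|^2$ is $O(k^{-2}k^{16/5})=o(k)$. Their contribution to $\langle T^*(g)\psi,V(g)\psi\rangle$ is

$$
\sum_i\Big\langle V_i^*\psi,\ g_i\sum_{j>i+D}g_jw_{j-2}+g_{i+2}\sum_{j<i+2-D}g_jw_j\Big\rangle .
$$

By (4.1), replacing every $w$ by $w_1$ changes the second vector by $O(k^{1/2})$. Since $\sum g_j=0$, the coefficient of $w_1$ is then

$$
-g_i\sum_{j=i+2-D}^{i+D}g_j+(g_{i+2}-g_i)\sum_{j<i+2-D}g_j=O(1).
$$

The second vector therefore has norm $O(k^{1/2})$. The whole contribution is $O(k^{-1}k^{8/5}k^{1/2})=o(k)$.

**Step 3: the terms with $|i-j|\le D$.** The operators $T_jV_i$ and $V_j^*V_i$ are invariant and act on the $N=5D+1$ sites $i-2D,\dots,i+3D$. They vanish on $\mathcal F_N$, so Proposition 3.4(b) applies to them.

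Up to vectors which are symmetric in the sites $i,\dots,i+2R-1$, the vector $\zeta_N$ is $\zeta_{2R}$ on these sites with all the other spins up. Hence $\sqrt2\,V_i\zeta_N$ is $\eta$ on the sites $i,\dots,i+D$ with all the other spins up. It follows that

$$
\sum_{|j-i|\le D}\langle V_j\zeta_N,V_i\zeta_N\rangle=\frac12\sum_r\alpha_r^2 .
$$

Write $\zeta(x)$ for the coefficients of $\zeta_N$. For $i\le x<y\le i+D$, only the indices $j\in\{x-1,x,y-1,y\}$ contribute to the coefficient of $|x,y\rangle$ in $\sqrt2\sum_{|j-i|\le D}T_j^*\zeta_N$. This coefficient is

$$
\begin{cases}\zeta(y-2)-\zeta(y-2)+\zeta(x)-\zeta(x)=0&\text{if }y\ge x+2,\\ \zeta(x-1)-\zeta(x)=-1&\text{if }y=x+1.\end{cases}
$$

Consequently

$$
\sum_{|j-i|\le D}\langle T_j^*\zeta_N,V_i\zeta_N\rangle=-\frac{\alpha_1}2=-\frac12 .
$$

There are $O(1/k)$ pairs with $|i-j|\le D$. In each of them we apply Proposition 3.4(b), and we replace $g_j$ by $g_i$ and $\|w_i\|^2$ by $\|w_1\|^2$. The error is $O(k^{5/2})$ per pair. Together with Step 2, this shows that the right side of (4.5) equals

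$$
\Big(2-\sum_r\alpha_r^2\Big)\|w_1\|^2\sum_ig_i^2+o(k).
$$

Since $\|w_1\|^2\sum g_i^2=O(k)$ and $R$ is arbitrary, (4.3) proves the claim (4.2).

**Step 4: summation over the modes.** Inserting (4.2) in (3.5) turns the coefficient $3$ into $4$. Summation by parts gives $T(g)\psi=-k^{-1}\sum_iF(ki)\nabla w_i$. Using (4.1) for the error in (3.5), we get

$$
\liminf_{k\to0}\ k^{-3}\Big\|\sum_iF(ki)\nabla w_i\Big\|^2\ge\frac12\int\big(pF'^2-\mu F''^2\big).\tag{4.6}
$$

Take $\theta\in C_c^\infty(0,1)$ with $0\le\theta\le1$, and set

$$
F_a(x)=\sqrt{2/M}\;\theta(x/M)\sin(\pi ax/M),\qquad a=1,\dots,[\lambda M/\pi].
$$

The Gram matrix of these functions is at most the identity. It is the limit, as $k\to0$, of the Gram matrix of the sequences $(\sqrt k\,F_a(ki))_i$. By Bessel's inequality and (3.2),

$$
\sum_ak\Big\|\sum_iF_a(ki)\nabla w_i\Big\|^2\le(1+o(1))\sum_{1\le i\le M/k}\nu(h_i).\tag{4.7}
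$$

For $l=1,2$ we have $\int(F_a^{(l)})^2=(\pi a/M)^{2l}\int\theta^2+O(1/M)$, uniformly in $a$. Thus, as $M\to\infty$,

$$
\frac1M\sum_a\int F_a'^2\to\frac{\lambda^3}{3\pi}\int\theta^2,\qquad\frac1M\sum_a\int F_a''^2\to\frac{\lambda^5}{5\pi}\int\theta^2 .
$$

We conclude by summing (4.6) over $a$, using (4.7), and letting $\int\theta^2\to1$. ∎

The second proposition provides the matching trial state.

**Proposition 4.3.** *We have $\displaystyle\limsup_{\delta\to0}k^{-5}e(\delta,0)\le-\frac1{10\pi}$.*

*Proof.* Fix $\varepsilon\in(0,\frac12)$ and an integer $R\ge4$. Constants may depend on both, except for $C_\varepsilon$, which is independent of $R$. We construct a state on a block of $\ell$ sites, with boundary layers of width $d$, where

$$
\ell=[k^{-15/8}],\qquad d=[k^{-3/4}].
$$

**Step 1: from bosons to spins.** Put $s=\sin\frac k2$ and $c=\cos\frac k2$, and consider the orthonormal bases of $\mathbb C^2$

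$$
u_j=\big(\cos\tfrac{jk}2,\sin\tfrac{jk}2\big),\qquad v_j=\big(-\sin\tfrac{jk}2,\cos\tfrac{jk}2\big).
$$

The product of the $u_j$ is the helix with pitch angle $k$.

Let $b_1,\dots,b_\ell$ be operators of the form $a(f)+a^*(g)$ which satisfy the canonical commutation relations. By the Stone–von Neumann theorem, the Fock space is the tensor product of the $\ell$ corresponding oscillator spaces and an auxiliary space. Let $\phi_0,\phi_1,\dots$ be the number states of an oscillator. Define contractions

$$
\Gamma_j=u_j\langle\phi_0|+v_j\langle\phi_1|=\langle\phi_0|(u_j+v_jb_j),\qquad\Gamma=\bigotimes_j\Gamma_j .
$$

For a vector $\Psi$ with finitely many particles, $\psi=\Gamma\Psi$ represents a positive functional on $\ell$ spins.

In the basis $u_j,v_j$ the expressions $\xi_i=u_i+v_ib_i$ read

$$
\xi_j=(1,b_j),\qquad\xi_{j\pm1}=(c\mp sb_{j\pm1},\ \pm s+cb_{j\pm1}).
$$

The $b_i$ commute, and multiplying out gives

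$$
\xi_j\wedge\xi_{j+1}=s+c\nabla b_j+sb_jb_{j+1},\tag{4.8}
$$

$$
(\xi_{j-1}\wedge\xi_j)\xi_{j+1}-(\xi_j\wedge\xi_{j+1})\xi_{j-1}=-A_ju_j+B_jv_j,
$$

where

$$
\begin{aligned}
A_j&=\Delta b_j+2s^2b_j+2sc\,b_j(b_{j+1}-b_{j-1})+2s^2b_{j-1}b_jb_{j+1},\\
B_j&=2s^2+2sc\,(b_{j+1}-b_{j-1})+W_j+2s^2b_{j-1}b_{j+1},\\
W_j&=b_j(b_{j-1}+b_{j+1})-2b_{j-1}b_{j+1}=2\nabla b_{j-1}\nabla b_j-b_j\Delta b_j .
\end{aligned}
$$

Let $P_j$ project onto the common kernel of $b_{j-1},b_j,b_{j+1}$. Since the remaining factors of $\Gamma$ are contractions, (3.2) yields

$$
\langle\psi,h_{j-1}\psi\rangle\le\tfrac12\|P_jA_j\Psi\|^2+\tfrac12\|P_jB_j\Psi\|^2\qquad(2\le j\le\ell-1).\tag{4.9}
$$

**Step 2: the Bogoliubov state.** For $\kappa\in[-\pi,\pi]$ put $y=\frac2k\sin\frac\kappa2$ and $t=2y^2-1$, and define the even functions

$$
\tau=-\operatorname{sign}(t)\min\{|t|,|t|^{-1},1-\varepsilon\},\qquad\gamma=(1-\tau^2)^{-1/2},\qquad\sigma=\tau\gamma .
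$$

Then $\gamma\le C_\varepsilon$ and $|\sigma|\le C_\varepsilon\min\{1,k^2/\kappa^2\}$. Choose $\chi_j\in[0,1]$ vanishing for $j=1,2,\ell-1,\ell$ and equal to $1$ for $d\le j\le\ell-d$, with $|\nabla\chi|\le C/d$ and $|\Delta\chi|\le C/d^2$.

We work in the Fock space over $L^2([-\pi,\pi],\frac{d\kappa}{2\pi})\oplus\mathbb C^\ell$. With $e_j(\kappa)=e^{ij\kappa}$ and $\hat e_j$ the standard basis of $\mathbb C^\ell$, set

$$
\tilde b_j=a(\gamma e_j)+a^*(\sigma e_j),\qquad b_j=\chi_j\tilde b_j+(1-\chi_j^2)^{1/2}a(\hat e_j).
$$

Both families satisfy the canonical commutation relations. The main part of the energy will come from

$$
L_j=\Delta\tilde b_j+\frac{k^2}2(\tilde b_j-\tilde b_j^*),\qquad L_j\Omega=-\frac{k^2}2\gamma(1+t\tau)\,e_j .
$$

The function $\gamma^2(1+t\tau)^2$ equals $4y^2(1-y^2)$ where $|t|\le1-\varepsilon$, and it vanishes where $t\ge(1-\varepsilon)^{-1}$. Elsewhere $0\le1+t\tau\le1-\tau^2\le2\varepsilon$, so the function is at most $2\varepsilon$. Since $\frac1{2\pi}\int_{-1}^1y^2(1-y^2)\,dy=\frac2{15\pi}$, for small $k$ we have

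$$
\|L_j\Omega\|^2\le\Big(\frac2{15\pi}+\varepsilon\Big)k^5.\tag{4.10}
$$

For $|i-j|$ bounded, integration in $\kappa$ also gives

$$
\begin{gathered}
\|\tilde b_j\Omega\|\le C_\varepsilon k^{1/2},\qquad\|\nabla\tilde b_j\Omega\|\le C_\varepsilon k^{3/2},\qquad\|\Delta\tilde b_j\Omega\|\le C_\varepsilon k^2,\\
|\langle\tilde b_i\tilde b_j\rangle|\le Ck,\qquad|\langle\tilde b_i\nabla\tilde b_j\rangle|\le Ck^2,\qquad|\langle\tilde b_iL_j\rangle|\le Ck^3 .
\end{gathered}\tag{4.11}
$$

For the fifth bound, note that $\langle\tilde b_i\tilde b_j\rangle=\int\gamma\sigma\cos((i-j)\kappa)\frac{d\kappa}{2\pi}$ and that a difference of two such cosines is $O(\kappa^2)$. For the sixth, note that the function $L_j\Omega$ is $O(k^2)$ and is supported in $|\kappa|\le Ck$. Using translation invariance and $[\tilde b_{j-1},\tilde b_j^*]=0$, we deduce

$$
\langle\nabla\tilde b_{j-1}\nabla\tilde b_j\rangle=-\langle\tilde b_{j-1}\Delta\tilde b_j\rangle=-\langle\tilde b_{j-1}L_j\rangle+\frac{k^2}2\langle\tilde b_{j-1}(\tilde b_j-\tilde b_j^*)\rangle=O(k^3).\tag{4.12}
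$$

In a polynomial in $b_1,\dots,b_\ell$ applied to $\Omega$ we may replace each $b_j$ by $\chi_j\tilde b_j$. The discrete Leibniz rule then gives, for all $j$,

$$
\|\nabla b_j\Omega\|\le Ck^{5/4},\qquad\|\Delta b_j\Omega\|\le Ck^2,\qquad|\langle\nabla b_{j-1}\nabla b_j\rangle|\le Ck^{5/2}.\tag{4.13}
$$

By (2.1), (2.2) and the second expression for $W_j$, it follows that

$$
\|A_j\Omega\|+\|B_j\Omega\|\le Ck^2\qquad(2\le j\le\ell-1).\tag{4.14}
$$

Call $j$ *interior* if $2d\le j\le\ell-2d$. Near such a site $b=\tilde b$, and

$$
b_j\Delta b_j=b_jL_j-\frac{k^2}2b_j^2+\frac{k^2}2b_jb_j^* .
$$

Moreover $P_jb_j^*=0$ and $P_jb_jb_j^*=P_j$. From (2.2), (4.11) and (4.12) we obtain $P_jW_j\Omega=-\frac{k^2}2P_j\Omega+O(k^3)$. This cancels the term $2s^2$ of $B_j$, which is responsible for the classical quartic energy. With $G_j=k\nabla b_j$, the same bounds give, for interior $j$,

$$
P_jA_j\Omega=P_jL_j\Omega+O(k^3),\qquad P_jB_j\Omega=2P_jG_j\Omega+O(k^3).\tag{4.15}
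$$

**Step 3: the cubic correction.** The vector $G_j\Omega$ is of the same order $k^{5/2}$ as $L_j\Omega$, so it has to be removed. Let $f(r)=r\,\vartheta(r/R)$, where $\vartheta$ is a fixed smooth function equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Then

$$
f(1)=1,\qquad f(2)=2,\qquad\sum_{r\ge2}(\Delta f(r))^2\le C_0/R,
$$

with $C_0$ depending only on $\vartheta$. We choose

$$
\Psi=(1+K)\Omega,\qquad K=\sum_{d\le x<x'\le\ell-d}f(x'-x)\,b_x^*b_{x'}^*G_x .
$$

In the next two displays $x$ ranges over $d\le x<\ell-d$. If $\Theta$ has at most six particles, (2.1) and (4.11) give

$$
\sum_x\|b_x\Theta\|^2\le C(1+\ell k)\|\Theta\|^2,\qquad\sum_x\|G_x\Theta\|^2\le Ck^2(1+\ell k^3)\|\Theta\|^2,\qquad\sum_x\|G_x\Omega\|^2\le C\ell k^5 .
$$

If $\Phi$ has at most three particles, then

$$
|\langle\Theta,K\Phi\rangle|\le C\sum_x\|b_x\Theta\|\|G_x\Phi\|.
$$

Taking $\Theta=K\Phi$ and applying the Cauchy–Schwarz inequality, we get

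$$
\|K\Phi\|\le C(\ell k^3)^{1/2}\|\Phi\|\le Ck^{9/16}\|\Phi\|,\qquad\|K\Omega\|\le C\ell k^3\le Ck^{9/8}.\tag{4.16}
$$

In view of (4.14), for $X=A_j$ or $X=B_j$ we thus have

$$
X\Psi=X\Omega+[X,K]\Omega+o(k^{5/2}).\tag{4.17}
$$

The operator $X$ commutes with every $G_x$. Therefore $[X,K]\Omega$ is a sum of a bounded number of terms, each a normally ordered monomial applied to some $G_x\Omega$ with $|x-j|\le R+1$. In particular it is $O(k^{5/2})$ for every $j$.

Let now $j$ be interior. The terms containing a factor $s$ are $O(k^{7/2})$. The terms whose monomial contains a factor $b_z$ are $O(k^3)$, because $\|b_zG_x\Omega\|\le Ck^3$ by (2.2) and (4.11). In the remaining terms we use $G_x\Omega=G_j\Omega+O(k^3)$. What is left comes from $\Delta b_j$ in $A_j$ and from the double contractions of $W_j$ in $B_j$:

$$
P_j[A_j,K]\Omega=P_j\sum_{r\ge2}\Delta f(r)\,(b^*_{j-r}+b^*_{j+r})\,G_j\Omega+O(k^3),
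$$

$$
[B_j,K]\Omega=\big(2f(1)-2f(2)\big)G_j\Omega+O(k^3)=-2G_j\Omega+O(k^3).
$$

By (2.1), the sum in the first line has norm at most $C_\varepsilon R^{-1/2}k^{5/2}$. The second line cancels the unwanted term in (4.15). From (4.9), (4.10), (4.15) and (4.17) we conclude that, uniformly for interior $j$,

$$
k^{-5}\langle\psi,h_{j-1}\psi\rangle\le\Lambda_{\varepsilon,R}+o(1),\qquad\Lambda_{\varepsilon,R}=\frac12\Big(\sqrt{\tfrac2{15\pi}+\varepsilon}+\frac{C_\varepsilon}{\sqrt R}\Big)^2 .
$$

For the other $O(d)$ values of $j$, (4.14) and (4.17) give $\langle\psi,h_{j-1}\psi\rangle\le Ck^4$.

**Step 4: normalization and gluing.** The map $\Gamma$ is isometric on the configurations without multiple occupancy. Hence

$$
1\ge\|\Gamma\Omega\|^2\ge1-\sum_j\|b_j^2\Omega\|^2\ge1-C\ell k^2,
$$

and $\|\psi\|\to1$ by (4.16).

Let $\Gamma'$ be obtained from $\Gamma$ by replacing $\Gamma_j$ and $\Gamma_{j+1}$ by $\langle\phi_0|$. In the same way $\|\Gamma'\Omega\|^2\ge1-C\ell k^2-Ck$. By (4.8), (4.13) and (4.16), uniformly for $1\le j<\ell$,

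$$
\sqrt2\,\|T_j\psi\|=\|\Gamma'(s+c\nabla b_j+sb_jb_{j+1})\Psi\|=\tfrac k2(1+o(1)).
$$

That is, $\langle\psi,Q_j\psi\rangle=\frac{k^2}8(1+o(1))$.

For $j=1,2,\ell-1,\ell$ we have $b_j\Psi=0$, so these spins are in the states $u_j$. On each block $n\ell+\{1,\dots,\ell\}$, $n\in\mathbb Z$, place the state represented by $\psi/\|\psi\|$, with every factor $\mathbb C^2$ rotated by the angle $n\ell k/2$. This rotation belongs to $SU(2)$, so it preserves the energy of the block.

In the product of these states, each $h_i$ which meets two blocks sees three consecutive vectors $u_j$, and has expectation $2s^4=O(k^4)$. The $Q_i$ which meet two blocks are nonnegative. A weak-$*$ limit point of the translation averages of the product is translation invariant, and (3.3) gives

$$
\frac{e(\delta,0)}{k^5}\le\Lambda_{\varepsilon,R}-\frac1{6\pi}+\frac{Cd}{\ell k}+o(1).
$$

Here $d/(\ell k)=O(k^{1/8})$. Letting $k\to0$, then $R\to\infty$, and finally $\varepsilon\to0$, we obtain the bound $\frac1{15\pi}-\frac1{6\pi}=-\frac1{10\pi}$. ∎

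*Proof of Theorem 4.1.* We write $\omega=\omega_{\delta,\beta}$, which satisfies (3.8). Let $U=U_\delta$ be any local observable on the sites $i\le0$, with $0\le U\le1$. The functionals

$$
\nu_1=\omega(U\,\cdot),\qquad\nu_2=\omega((1-U)\,\cdot)
$$

on the sites $i\ge1$ are admissible, and their sum is $\omega$. From any sequence $\delta\to0$ we can extract a subsequence along which $\nu_a(1)\to\mu_a$ and $8k^{-2}\nu_a(Q_1)\to p_a$, with $\mu_1+\mu_2=1$. Adding the two inequalities given by Proposition 4.2, and using translation invariance, we find

$$
\liminf\frac{\omega(h_1)}{k^5}\ge\sum_{a=1,2}\Big(\frac{p_a\lambda_a^3}{6\pi}-\frac{\mu_a\lambda_a^5}{10\pi}\Big)\qquad\text{for all }\lambda_1,\lambda_2\ge0.\tag{4.18}
$$

**(i)** Choose $\lambda_1=\lambda_2=1$ in (4.18). By (3.3), $\liminf k^{-5}e(\delta,0)\ge-\frac1{10\pi}$. The opposite inequality is Proposition 4.3.

**(ii)** Let $\beta=0$. By (i) and (3.3), equality holds in (4.18) for $\lambda_1=\lambda_2=1$. The right side is therefore stationary at this point, which means $p_a=\mu_a$. Since the sequence and the observables $U_\delta$ were arbitrary,

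$$
\omega(UQ_1)=\frac{k^2}8\,\omega(U)+o(k^2)\qquad\text{uniformly in }U.\tag{4.19}
$$

The choice $U=1$ proves the first assertion. Now apply (4.19) to $U=Q_{-r,0}$ as well, translate, and insert the result in (3.9). Uniformly in $r\ge1$,

$$
\mathcal C(r+2)-2\,\mathcal C(r+1)+\mathcal C(r)=-k^2\,\mathcal C(r)+o(k^2).
$$

The sequence $\cos(kr)$ satisfies the same relation. Moreover $\mathcal C(1)$ and $\mathcal C(2)$ are both $1+O(k^2)$, because $\omega(Q_{0,2})\le4\,\omega(Q_1)$. Summing twice, we see that $z_r=\mathcal C(r)-\cos(kr)$ satisfies

$$
|z_r|\le o(1)+Mk\sum_{1\le r'<r}|z_{r'}|\qquad(1\le r\le M/k).
$$

The discrete Gronwall inequality concludes the proof of (ii).

**(iii)** By symmetry we may assume $\beta\ge0$. For the upper bound on the energy we use two trial states: the fully polarized state, and the $SU(2)$ average of $\omega_{\delta,0}$.

For the lower bound fix $M\ge1$ and $\varepsilon>0$, and put

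$$
N=[M/k],\qquad\bar S=\frac1N\sum_{i=-N+1}^0S_i .
$$

For $-N<i<j\le0$ we have $\omega(S_i\cdot S_jQ_1)=\langle w_1,S_i\cdot S_jw_1\rangle$. By Proposition 3.4(a), replacing $w_1$ by $w_{j+1}$ costs $O(k^{5/2})$. Thus (3.9) gives

$$
\omega(S_i\cdot S_jQ_1)=-\tfrac1{32}\Delta\mathcal C(j-i+1)+O(k^{5/2}).
$$

The sum over $i<j$ telescopes. Using $-3\le\mathcal C(r)\le1$ for $r\ge1$ and $\mathcal C(2)-\mathcal C(1)=O(k^2)$, we obtain

$$
\begin{aligned}
\omega(|\bar S|^2Q_1)&=\frac{3\,\omega(Q_1)}{4N}-\frac{\mathcal C(N+1)-\mathcal C(1)-N(\mathcal C(2)-\mathcal C(1))}{16N^2}+O(k^{5/2})\\
&\le k^2\big(M^{-2}+o(1)\big).
\end{aligned}
$$

Let $U$ be the spectral projection of $\bar S^z$ on $(\varepsilon,\infty)$. Then $U\le\varepsilon^{-2}|\bar S|^2$, so $p_1\le8(M\varepsilon)^{-2}$. Also $\omega(S_0^z)=\omega(\bar S^z)\le\frac12\omega(U)+\varepsilon$. By (3.3), and by (4.18) with $\lambda_1=0$ and $\lambda_2=1$,

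$$
\begin{aligned}
\liminf\frac{e(\delta,\beta)}{k^5}&\ge-\frac{\mu_2}{10\pi}-\frac{\beta\mu_1}2-\beta\varepsilon-\frac{p_1}{6\pi}\\
&\ge-\max\Big\{\frac1{10\pi},\frac\beta2\Big\}-\beta\varepsilon-\frac1{(M\varepsilon)^2}.
\end{aligned}
$$

Letting $M\to\infty$ and then $\varepsilon\to0$ proves the convergence of the energy.

Finally, $-\omega_{\delta,\beta}(S_0^z)$ is a supergradient at $\beta$ of the concave function $k^{-5}e(\delta,\cdot)$. When concave functions converge pointwise, their supergradients converge to the derivative of the limit wherever it exists. This proves the statement on the magnetization. ∎

**Remark 4.4.** In [8] the couplings are normalized to $-1$ and $J$. In that normalization Theorem 4.1 gives, as $J\downarrow\frac14$, the energy per site $-\frac3{10}(12\pi)^{2/3}(J-\frac14)^{5/3}$ and the pitch angle $(12\pi(J-\frac14))^{1/3}$. These are formulas (45) and (44) of [8], with the constant left undetermined there equal to $f(0)=\frac1{30\pi}$.
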